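# A Hurwitz–Xiao theorem for symplectic 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite group of symplectomorphisms of a minimal symplectic 4-manifold of Kodaira dimension 2 has order at most $cK^2$, where $c$ is a universal constant. This answers a question of W. Chen. We also remove the hypothesis $b^+>1$ from Chen's bound on symplectic actions of prime order, and make that bound linear.

## 1. Introduction

All 4-manifolds are closed and connected, and all actions are effective. Let $(X,\omega)$ be a symplectic 4-manifold that is neither rational nor ruled, with minimal model $(X',\omega')$. Its Kodaira dimension $\kappa$ is $0$ if $K_{X'}$ is torsion, $1$ if $K_{X'}^2=0<K_{X'}\cdot\omega'$, and $2$ if both of these numbers are positive.

**Previous results.** Xiao [X1, X2] proved that $|\mathrm{Aut}(X)|\le 42^2K_X^2$ for a minimal complex surface of general type. The symplectic analogue known so far is the main theorem of Chen [Ch1]. Suppose that $b^+>1$, that $[\omega]$ is rational, and that $X$ is not a minimal manifold with $\chi=\sigma=0$. Then every symplectic action of prime order $p$ satisfies
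$$p\le c\,(1+b_1^2+b_2^2)\,C_\omega^2,\qquad C_\omega=N_\omega\,K_X\cdot\omega,$$
where $N_\omega$ is the least positive integer making $N_\omega[\omega]$ integral. Chen asked [Ch1, Question 1.5(2)] whether $|G|\le cK_X^2$ for every finite symplectic group $G$ when $X$ is minimal with $\kappa=2$.

To my knowledge, the other results on this problem concern special classes. These are $K^2=0$ or $K=0$ [CK, Ch3, JP], and rational homology projective planes [Ch1, Ch4]. The Jordan property proved in [MS] bounds the index of an abelian subgroup, but not the order of the group.

**New results.** We answer Chen's question affirmatively.

**Theorem A.** *There is a universal constant $c_0$ with the following property. If $(X,\omega)$ is a minimal symplectic 4-manifold with $K_X^2>0$ and $K_X\cdot\omega>0$, then every finite group $G$ of symplectomorphisms of $X$ satisfies*
$$|G|\le c_0K_X^2 .$$
*If $b^+(X/G)>1$, then $|G|\le 616\,K_X^2$.*

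There is no hypothesis on $G$, on $b^+(X)$ or on $[\omega]$. Linear growth is optimal: the square of a Hurwitz curve has $42^2K^2$ automorphisms. By equivariant blow-down (§2.1), every $X$ with $\kappa=2$, minimal or not, satisfies the purely topological bound
$$|G|\le c_0\,(4+5b^+(X)).\tag{1.1}$$

The second theorem covers all cases of Chen's theorem, and also $b^+=1$.

**Theorem B.** *Let $(X,\omega)$ be a symplectic 4-manifold that is not rational, not ruled, and not minimal with $\chi=\sigma=0$. If $\kappa=1$ and $b^+>1$, assume that $[\omega]$ is rational. Put*
$$d=\begin{cases}0&\text{if }\kappa\neq1,\\ \text{the divisibility of }K_{X'}\text{ modulo torsion}&\text{if }\kappa=1,\ b^+=1,\\ C_\omega&\text{if }\kappa=1,\ b^+>1.\end{cases}$$
*Then every symplectic action of prime order $p$ on $X$ satisfies $p\le c_1(1+b_1+b_2+d)$, where $c_1$ is universal.*

The linear dependence on $d$ is optimal. The manifolds $X_p$ of [Ch1, Example 1.3] have $b^+=1$, $b_1=0$, $b_2=10$ and $d=2p-1$.

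The case $\kappa\le1$, $b^+>1$ of Theorem B can be extracted from Chen's proof, and the case $\kappa=0$ overlaps with [CK, Ch3]. We include short proofs of both. We do not compute $c_0$, and we do not remove the rationality assumption when $\kappa=1$ and $b^+>1$.

**Method.** Following [X1, Ch2], we work on a resolution of $X/G$, where $K_X^2/|G|$ is the square of a nef log canonical class. We carry out the minimal model program numerically, with Seiberg–Witten wall crossing in place of Riemann–Roch. The plan of proving boundedness first and then using a chain condition on the coefficients comes from algebraic geometry [Al, HMX]. Vanishing theorems and the Bogomolov–Miyaoka–Yau inequality are not available here. We obtain boundedness instead from the lattice estimates of §6.

"Bounded" always means bounded by a universal constant.

## 2. The resolved quotient

### 2.1. Standard facts

Let $(M,\Omega)$ be a symplectic 4-manifold with canonical class $K$ and any compatible almost complex structure. We identify $H_2$ with $H^2$ and work modulo torsion.

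A *curve* is an irreducible closed pseudoholomorphic curve. A *divisor* is a finite real combination of curves, and it is *effective* if its coefficients are nonnegative. A class is effective if it is represented by an effective divisor, possibly zero. It is *nef* if it is nonnegative on all curves.

**(F1)** Distinct curves have nonnegative intersection number, which is positive if they meet. Every curve satisfies $C^2+K\cdot C\ge-2$, with equality only for embedded spheres [MW]. The class $K$ is characteristic, $b_1+b^+$ is odd, and $K^2=2\chi+3\sigma=4-4b_1+5b^+-b^-$.

**(F2)** If $b^+>1$, then $K$ is effective [Ta].

**(F3)** If $b^+=1$, then every integral class $A$ with $A^2-K\cdot A\ge b_1$ and $\Omega\cdot(K-A)<0$ is effective. Indeed, by wall crossing and symmetry [LL, Lemmas 3.3(1) and 2.3], one of $A$ and $K-A$ has nonzero Seiberg–Witten invariant in Taubes' chamber. That class is effective by [Ta].

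**(F4)** If $M$ is neither rational nor ruled, then $K\cdot\Omega\geq0$. If it is also minimal, then $K^2\ge0$ [Liu, Ta].

When $b^+=1$, we use the elementary properties of a form of signature $(1,b^-)$ under the name *Hodge index theorem*. Put $\mathcal P=\{x:x^2>0,\ \Omega\cdot x>0\}$. Every class in $\mathcal P$ is effective: apply (F3) to large multiples of rational classes and take convex combinations. In particular, a nef class of nonnegative square lies in $\overline{\mathcal P}$.

*If $M$ is minimal and neither rational nor ruled, then $K$ is nef.* Indeed, a curve with $K\cdot C<0$ has $C^2<0$, either by (F2) or by (F4) and the Hodge index theorem. By (F1) it would be a $(-1)$-sphere.

A finite symplectic action on a manifold that is neither rational nor ruled descends to a minimal model. If the manifold is not minimal, an invariant compatible almost complex structure has a holomorphic $(-1)$-sphere [Ch1, Lemma 2.3]. Distinct exceptional classes are orthogonal [LL, Lemma 3.5]. So the translates of this sphere are equal or disjoint, and can be blown down equivariantly.

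### 2.2. The construction

From now on $X$ is minimal and neither rational nor ruled. Let $G$ be a finite group of symplectomorphisms, with quotient map $\pi:X\to Y=X/G$. Let $\Sigma\subset X$ be the set of points with nontrivial stabilizer.

**Lemma 2.1.** *There is an invariant $\omega$-compatible almost complex structure $J$ that is integrable near $\Sigma$.*

*Proof.* Let $\Sigma_0$ be the finite set of points whose stabilizer fixes no nonzero tangent vector. Then $\Sigma$ is the union of $\Sigma_0$ and finitely many embedded symplectic surfaces $S$, which meet one another only in $\Sigma_0$. Choose an invariant compatible almost complex structure that is standard in equivariant Darboux charts around $\Sigma_0$.

Each $S$ is now a Riemann surface. Its normal bundle is a Hermitian line bundle with the normal connection, and hence is holomorphic. On the total space, the form
$$\mathrm{pr}^*(\omega|_S)+\tfrac i2\partial\bar\partial|\xi|^2$$
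is Kähler near the zero section. It agrees with $\exp^*\omega$ along the zero section and over a neighbourhood of $S\cap\Sigma_0$.

Moser's argument, with the fibrewise radial primitive, corrects $\exp$ to a symplectic embedding without changing it near $\Sigma_0$. All these constructions are equivariant. They give an invariant Kähler structure with form $\omega$ near $\Sigma$. After shrinking the neighbourhood, extend its complex structure to an invariant compatible $J$. ∎

Near $\pi(\Sigma)$, the space $Y$ is a complex surface with quotient singularities. Let $\rho:Z\to Y$ be its minimal resolution. Then $Z$ is a smooth almost complex manifold, and we write $K$ for its canonical class.

We call the curves $R_j$ contracted by $\rho$ the *resolution curves*. They are embedded spheres with $R_j^2\le-2$, and their intersection matrix is negative definite. Resolving preserves $b_1$ and $b^+$, and adds the number of resolution curves to $b^-$.

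**Lemma 2.2.** *The almost complex structure of $Z$ is compatible with a symplectic form $\Omega$.*

*Proof.* We use the usual smoothing of Kähler potentials; compare [Va]. Let $D=\rho^{-1}\pi(\Sigma)$, and let $U$ be a neighbourhood of $D$ on which the structure is integrable.

On $U$, the form $\omega$ defines a closed positive $(1,1)$-current. It is smooth off $D$, and invariant Kähler potentials on $X$ give it continuous local potentials. Away from the resolution curves it locally dominates a Hermitian form. This is because, for local coordinates $w_1,w_2$ on $Y$, the form $\omega$ dominates a small multiple of $\pi^*i\partial\bar\partial(|w_1|^2+|w_2|^2)$.

A $\rho$-ample divisor supported on the resolution curves has a curvature form that is positive near those curves and compactly supported in $U$. Adding a small multiple of this form gives a strictly positive current $\theta+i\partial\bar\partial u$. Here $\theta$ is smooth and closed, and $u$ is continuous and smooth off $D$.

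Choose a smooth function $h$ equal to $-1$ near $D$ and to $1$ outside a compact subset of $U$. For small $\eta>0$, the current $\theta+i\partial\bar\partial(u+\eta h)$ is still strictly positive. Richberg's approximation theorem (see [De]) gives a smooth $u'$ with $|u'-u|<\eta/2$ and $\theta+i\partial\bar\partial u'>0$.

A sufficiently fine regularized maximum of $u'$ and $u+\eta h$ equals $u'$ near $D$, and equals $u+\eta$ outside a compact set. It therefore defines a Kähler form on $U$ that glues to $\omega$. ∎

Let $P_Y\in H^2(Y;\mathbb Q)$ satisfy $\pi^*P_Y=K_X$. Put $P=\rho^*P_Y$ and $\phi=\pi^*\rho_*$. Then
$$P^2=K_X^2/|G|,\qquad P\cdot R_j=0,\qquad \phi(P)=K_X,\qquad\phi(R_j)=0 .$$

Let $C\subset Z$ be any curve other than a resolution curve. The preimage of $\rho(C)$ in $X$ is complex analytic near $\Sigma$ and is an unbranched cover elsewhere. It is therefore a finite union of $J$-curves. The divisor $\phi(C)$ is $r(C)$ times their sum, where $r(C)\geq1$ is the ramification index of $\pi$ along them. Since $K_X$ is nef, **$P$ is nef**.

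The $|G|$-th power of the canonical bundle of $X$ descends to a line bundle on $Y$. Comparing its pullback meromorphically along $D$ with the canonical bundle of $Z$ gives the usual ramification formula
$$P=K+\Delta,\qquad \Delta=\sum_C(1-\ell(C))\,C .$$
Here $\ell(C)\in\frac1{|G|}\mathbb Z$, and
$$\ell(C)=1/r(C)\quad\text{if $C$ is not a resolution curve.}\tag{2.1}$$
Also $0<\ell(R_j)\le1$, because quotient pairs are klt [KM, Proposition 5.20] and the resolution is minimal. Thus $\Delta$ is effective, with coefficients less than $1$.

Write $n_j=-R_j^2$. From $0=P\cdot R_j\ge n_j-2-(1-\ell(R_j))n_j$ we obtain
$$\ell(R_j)\le 2/n_j.\tag{2.2}$$

Theorem A asks for a universal positive lower bound on $v:=P^2$ whenever $v>0$.

## 3. Numerical contractions

We never blow $Z$ down geometrically. A *contraction* is a sequence of distinct curves $e_1,\dots,e_n$, possibly empty, such that the recursively defined divisors
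$$E_k=e_k+\sum_{i<k}(e_k\cdot E_i)E_i$$
satisfy $E_k^2=K\cdot E_k=-1$. The $E_k$ are then pairwise orthogonal.

For a class or divisor $D$, put
$$m_i(D)=D\cdot E_i,\qquad D_{(k)}=D+\sum_{i\le k}m_i(D)E_i,\qquad \bar D=D_{(n)} .$$
On classes, $D\mapsto\bar D$ is the orthogonal projection to $\langle E_1,\dots,E_n\rangle^\perp$. In particular $\bar K=K-\sum E_i$. We have
$$\begin{aligned}D_{(k)}\cdot D'_{(k)}&=D\cdot D'+\sum_{i\le k} m_i(D)m_i(D'),\\ D_{(k)}^2+K\cdot D_{(k)}&=D^2+K\cdot D+\sum_{i\le k} m_i(D)(m_i(D)-1).\end{aligned}\tag{3.1}$$

The first formula shows by induction that $m_i(C)\geq0$ for every curve $C\notin\{e_1,\dots,e_i\}$. So each $E_i$ is an effective integral divisor, and $u_i:=P\cdot E_i\ge0$.

Call the curves other than the $e_i$ *surviving*. If $C$ survives, then $\bar C$ is effective and nonzero, and $\bar C^2+K\cdot\bar C\ge-2$. Distinct surviving curves satisfy $\bar C\cdot\bar C'\ge0$. Since $\bar e_i=0$, the class $\bar P$ is nef.

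If a curve has $\bar C^2<0$ and $K\cdot\bar C<0$, then both numbers equal $-1$. The contraction can then be extended by $e_{n+1}=C$.

The next two lemmas are numerical versions of the minimal model program with scaling and of the rationality theorem.

**Lemma 3.1.** *If $b^+(Z)>1$, there is a contraction with $\bar K$ nef and effective. If $b^+(Z)=1$ and $P^2>0$, there is a contraction satisfying one of the following.*

*(a) $\bar K$ is nef and $\bar K^2\ge0$.*

*(b) For some $\mu>0$, the class $\bar P+\mu\bar K$ is nef of square zero, and $0\le u_1\le\dots\le u_n\le\mu$.*

*Proof.* Every contraction has length at most $b^-(Z)$. If $b^+>1$, take a maximal one. By (F2), $\bar K$ is a nonnegative combination of classes $\bar C$. So $\bar K\cdot C<0$ would imply $\bar C^2<0$, contradicting maximality.

Let $b^+=1$. Suppose that $e_1,\dots,e_k$ have been chosen so that $L(t)=P_{(k)}+tK_{(k)}$ is nef of positive square at $t=u_k$. This holds for $k=0$ with $u_0=0$. Increase $t$ for as long as both properties persist, and let $\tau$ be the supremum. If $\tau=\infty$, we have (a). If $L(\tau)^2=0$, we have (b) with $\mu=\tau$.

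Otherwise, there is $\varepsilon>0$ such that $L(t)$ lies in $\mathcal P$ but is not nef for $\tau<t\le\tau+\varepsilon$. A curve on which such an $L(t)$ is negative is also negative on $L(\tau+\varepsilon)$. It is therefore one of the finitely many components of a fixed effective representative of $L(\tau+\varepsilon)$.

Letting $t\downarrow\tau$, we find a curve $C$ with $L(\tau)\cdot C=0$ and $K_{(k)}\cdot C<0$. The Hodge index theorem gives $C_{(k)}^2<0$. Put $e_{k+1}=C$. Then $u_{k+1}=\tau$ and $P_{(k+1)}+\tau K_{(k+1)}=L(\tau)$, so the induction continues. ∎

**Lemma 3.2.** *Let $b^+(Z)=1$, and let $L$ be a nef real class with $L^2=0$ and $K\cdot L<0$. Then $L=\alpha F$, where $\alpha>0$ and $F$ is a primitive integral class with $K\cdot F=-2$.*

*Proof.* Suppose that an integral class $A$ satisfies $\frac12K\cdot L<A\cdot L<0$. Dirichlet approximation gives integral classes $tL+A_t$, for a sequence $t\to\infty$, with $A_t\to A$. We have
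$$(tL+A_t)^2-K\cdot(tL+A_t)=t\,(2A_t\cdot L-K\cdot L)+O(1)\longrightarrow\infty ,$$
and $\Omega\cdot L>0$. By (F3) these classes are eventually effective. But they are eventually negative on the nef class $L$, a contradiction.

So the group of values $A\cdot L$, with $A$ integral, equals $\alpha\mathbb Z$ for some $\alpha\ge-\frac12K\cdot L$. By unimodularity, $F=L/\alpha$ is integral and primitive. Finally, $-2\le K\cdot F<0$, and $K\cdot F\equiv F^2=0\pmod 2$. ∎

## 4. The case of nef $\bar K$

**Proposition 4.1.** *Suppose that $v>0$ and that some contraction has $\bar K$ nef with $\bar K^2\ge0$. Then $v\ge1/616$.*

*Proof.* Let $C_1,\dots,C_s$ be the surviving components of $\Delta$.

*Claim. Let $\Theta=\sum x_aC_a$, with $0\le x_a\le\frac12$ and $m_i(\Theta)\le1$ for all $i$. If $M=\bar K+\bar\Theta$ is nef, then $v\ge M^2$.*

We have
$$P-M=\sum(1-m_i(\Theta))E_i+\Delta-\Theta .$$
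By (2.1), only resolution curves can have negative coefficients in this divisor. Write it as $D_+-D_-$, with $D_\pm$ effective and without common components. If $D_-\ne0$, then
$$0\ge(P-M)\cdot D_-\ge-D_-^2>0,$$
which is impossible. So $P-M$ is effective, and $P^2-M^2=(P+M)\cdot(P-M)\ge0$. This proves the claim.

Taking $\Theta=0$ gives $v\ge\bar K^2$. We may therefore assume $\bar K^2=0$.

*Case 1: $q=\bar K\cdot C\ge1$ for some $C=C_a$.* Put $m=\max(1,m_1(C),\dots,m_n(C))$. By (3.1),
$$\bar C^2\ge m(m-1)-2-q\ge m(m-1)-3q .$$
Take $\Theta=C/(3m)$. Then $M\cdot C\ge0$, so $M$ is nef, and
$$v\ge\frac{2q}{3m}+\frac{\bar C^2}{9m^2}\ge\frac{q}{3m}+\frac{m-1}{9m}\ge\frac19 .$$

*Case 2: $\bar K\cdot C_a=0$ for all $a$.* Then $\bar\Delta^2=\bar P^2\ge v>0$. So the largest eigenvalue $\lambda$ of the matrix $Q=(\bar C_a\cdot\bar C_b)$ is positive.

The matrix $Q+2I$ has nonnegative integer entries and even diagonal. It is thus the adjacency matrix of a multigraph, with loops allowed. A simple graph whose largest eigenvalue exceeds $2$ has largest eigenvalue at least that of the tree $E_{10}$, which exceeds $2.0065$ [CDG]. A connected multigraph with a loop or a multiple edge has largest eigenvalue $2$ or at least $\sqrt5$, as its subgraphs on at most three vertices show. Hence $\lambda>0.0065$.

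Let $(x_a)$ be a nonnegative unit eigenvector for $\lambda$. Using the Euclidean norm, put
$$\mathbf m_i=(m_i(C_a))_a,\qquad m=\max(2,|\mathbf m_1|,\dots,|\mathbf m_n|).$$
The claim applies to $\Theta=\frac1m\sum x_aC_a$ and gives $v\ge\lambda/m^2$. If $m=2$, this exceeds $1/616$.

Otherwise $m=|\mathbf m_i|\ge\sqrt5$ for some $i$. By (3.1),
$$\mathbf m_i^TQ\,\mathbf m_i\ge m^4-\sum_a m_i(C_a)^2\,(m_i(C_a)+2)\ge m^2(m^2-m-2).$$
Therefore $\lambda/m^2\ge1-1/m-2/m^2>1/7$. ∎

By Lemma 3.1, this proves the second assertion of Theorem A.

## 5. A limit argument

**Proposition 5.1.** *Consider a sequence of actions as in §2.2, each equipped with a contraction. Let $C_1,\dots,C_s$ be the surviving components of $\Delta$. Assume that:*

1. *$s$, $\bar C_a\cdot\bar C_b$ and $K\cdot\bar C_a$ are constant along the sequence;*
2. *$\ell(C_a)\to\lambda_a$ for each $a$, and $u_i\to0$ uniformly in $i$;*
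3. *$\bar K+\sum_a(1-\lambda_a)\bar C_a=0$ in every term.*

*Then $K_X\cdot\omega\le0$ for some term of the sequence.*

The lengths of the contractions are not assumed to be bounded.

*Proof.* **Step 1: isolating a bounded set of indices.** We use a numerical form of the classical proximity relations. By (3.1), $m_i(e_k)\in\{0,1\}$ for $i<k$. Write $i\to k$ if $i<k$ and $m_i(e_k)=1$. Then $e_k=E_k-\sum_{i\to k}E_i$. For $j<k$,
$$0\le e_j\cdot e_k=[j\to k]-\#\{i:i\to j,\ i\to k\},$$
where the bracket is $1$ or $0$.

So if $i\to j$ and $i\to k$ with $j<k$, then $j\to k$, and $i$ is the only index with arrows to both $j$ and $k$. It follows that at most two arrows leave any index. Indeed, if $i\to j,k,l$ with $j<k<l$, then both $i$ and $j$ would have arrows to $k$ and $l$.

Put $R=\sum C_a$ and $m_i=m_i(R)$. Since $R\cdot e_k\ge0$,
$$m_k\ge\sum_{i\to k}m_i .\tag{5.1}$$
Since $R^2+K\cdot R\ge-2s$, assumption 1 and (3.1) bound $\sum m_i(m_i-1)$ along the sequence. Define
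$$S=\{i:m_i\ge2\}\ \cup\ \{i:m_i=1,\text{ and }i\to k\text{ for some $k$ with }m_k\ge2\}.$$
By (5.1), $|S|\le\sum_{m_k\ge2}(1+m_k)$, which is also bounded along the sequence. The set $S$ has two further properties.

*(i) If $i\in S$ and $i\to j$, then $j\in S$.* This is clear from (5.1) if $m_i\ge2$. Otherwise $m_i=1$ and $i\to k$ with $m_k\geq2$, and we may assume $j\neq k$. If $j<k$, then $j\to k$ and $m_j\ge1$. If $j>k$, then $k\to j$ and $m_j\ge2$. In both cases $j\in S$.

*(ii) Put $t_i=m_i+\#\{k:i\to k\}$. If $i\notin S$, then $t_i\le2$.* Otherwise $m_i=1$, and $i\to j,k$ for some $j<k$. Then $j\to k$ and $m_k\ge m_i+m_j\ge2$, so $i\in S$.

Pass to a subsequence along which the ordered set $S$, its arrows, and the numbers $m_i(C_a)$ for $i\in S$ are constant.

**Step 2: limiting coefficients.** Intersecting $P=K+\Delta$ with $E_i$ gives
$$\ell(e_i)=u_i+(2-t_i)+\sum_am_i(C_a)\,\ell(C_a)+\sum_{k:\,i\to k}\ell(e_k).\tag{5.2}$$
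In each term of the sequence, put $\lambda(C_a)=\lambda_a$. Define by descending induction
$$\lambda(e_i)=(2-t_i)+\sum_am_i(C_a)\,\lambda_a+\sum_{k:\,i\to k}\lambda(e_k).\tag{5.3}$$

Let $C$ range over the $C_a$ and the $e_i$. By (5.3), the class $K+\sum_C(1-\lambda(C))C$ is orthogonal to every $E_i$. So it equals its projection, which vanishes by assumption 3. Hence
$$P=\sum_C(\lambda(C)-\ell(C))\,C .\tag{5.4}$$

By (i), for $i\in S$ the number $\lambda(e_i)$ is constant along the sequence and equals $\lim\ell(e_i)$. In particular it is nonnegative.

**Step 3: discreteness.** Let $\Gamma$ be the additive monoid generated by $1$, the $\lambda_a$, and the $\lambda(e_i)$ with $i\in S$. These are finitely many nonnegative numbers, so $\Gamma\cap[0,2]$ is finite. Hence there is $\vartheta\in(\frac12,1)$ such that, for all $\gamma\in\Gamma$ and all integers $r\ge1$,
$$\gamma>1/r\ \Longrightarrow\ \vartheta\gamma>1/r .\tag{5.5}$$

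In a sufficiently late term of the sequence,
$$\lambda(C)\in\Gamma\quad\text{and}\quad\ell(C)\ge\vartheta\lambda(C)\tag{5.6}$$
hold for all $C_a$ and for all $e_i$ with $i\in S$. Fix such a term. For $i\notin S$, the integer $2-t_i$ is nonnegative by (ii), and $u_i\ge0$. Descending induction in (5.2) and (5.3) therefore gives (5.6) for every $e_i$.

If $C$ is not a resolution curve, then $\ell(C)=1/r(C)$. So (5.5) and (5.6) force $\lambda(C)\le\ell(C)$. Now apply $\phi$ to (5.4). The resolution curves disappear, and we conclude that $-K_X$ is effective. ∎

## 6. Proof of Theorem A

By Lemma 3.1 and Proposition 4.1, it suffices to treat $b^+(Z)=1$ and alternative (b). We may assume $0<v\le10^{-4}$.

Put $L=\bar P+\mu\bar K$. If $L\neq0$, then $\mu K\cdot L=-P\cdot L<0$, and Lemma 3.2 applies. Thus
$$P=\mu\Big(aF-\bar K-\sum\beta_iE_i\Big),\qquad 0\le\beta_1\le\dots\le\beta_n\le1,\tag{6.1}$$
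where $\beta_i=u_i/\mu$. Either $a=0$ and we put $F=0$, or $a>0$ and $F=\bar F$ is a nef integral class with $F^2=0$ and $K\cdot F=-2$.

Let $B$ be obtained from $\Delta$ by raising the coefficients of all resolution curves to $1$. Every component of $\Delta$ has coefficient at least $\frac12$ in $B$.

**Lemma 6.1.** *If $N$ is a nef integral class with $N^2\ge0$, then*
$$P\cdot N\le(K+B)\cdot N\le P\cdot N+\frac{2(P\cdot N)^2}{v}.$$

*Proof.* The numbers $x_j=N\cdot R_j$ are nonnegative integers, and $(K+B-P)\cdot N=\sum\ell(R_j)x_j$. Put $N'=N+\sum(x_j/n_j)R_j$. Since distinct resolution curves intersect nonnegatively, the Hodge index theorem gives
$$\sum\frac{x_j^2}{n_j}\le N'^2\le\frac{(P\cdot N')^2}{v}=\frac{(P\cdot N)^2}{v}.$$
By (2.2), $\sum\ell(R_j)x_j\le2\sum x_j^2/n_j$. ∎

**Lemma 6.2.** *Let $N=F$, or $N=-K_{(k)}$ for some $k$. If $N^2=0$ and $P\cdot N>0$, then $P\cdot N\ge\sqrt v/10$.*

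*Proof.* Put $y=P\cdot N/\sqrt v$. Suppose first that $N$ is nef. We have $K\cdot N\in\{0,-2\}$, and $B\cdot N$ is a sum of numbers $1-1/r$ with $2\le r\le\infty$. Since $(K+B)\cdot N>0$, Hurwitz's classical estimate gives $(K+B)\cdot N\ge1/42$. By Lemma 6.1,
$$y/100+2y^2\ge1/42,$$
and so $y\ge1/10$.

Suppose now that $N=-K_{(k)}$ is not nef. Then some curve $C$ has $q=K\cdot C_{(k)}\ge1$, and hence $C_{(k)}^2\ge-2-q\ge-3q$. Thus
$$(N-tC_{(k)})^2\ge qt(2-3t)>0\qquad\text{for }0<t\le\tfrac13 .$$
Consequently $P\cdot(N-tC_{(k)})$ cannot vanish on this interval, and it stays positive. Since $C_{(k)}$ is effective, the Hodge index theorem gives
$$P\cdot N\ge P\cdot\big(N-\tfrac13C_{(k)}\big)\ge\sqrt{v/3}.\qquad∎$$

**Lemma 6.3.** *We have $\mu\le25\sqrt v$ and $a\le201$.*

*Proof.* Put $w=v/\mu^2$. Since $P\cdot\Delta\ge0$, we have $K\cdot P\le v$. By (6.1),
$$w=4a+\bar K^2-\sum\beta_i^2,\qquad -2a-\bar K^2+\sum\beta_i\le v/\mu=\sqrt{vw}.$$
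Adding these gives
$$2a+\sum\beta_i(1-\beta_i)\le\varepsilon:=w+\sqrt{vw}.\tag{6.2}$$

Suppose that $w<1/625$, so that $\varepsilon<1/500$. The set $I=\{i:\beta_i>\frac12\}$ has the form $\{k+1,\dots,n\}$. Put
$$N=-K_{(k)}=-\bar K-\sum_{i\in I}E_i .$$
Term by term, $\big|\sum\beta_i^2-|I|\big|\le3\sum\beta_i(1-\beta_i)$. Therefore
$$|N^2|=\Big|w-4a+\sum\beta_i^2-|I|\Big|\le w+3\varepsilon<1 .$$
Hence $N^2=0$, that is, $\bar K^2=|I|$. It follows that
$$0\le P\cdot N=\mu\Big(2a+\sum_{i\in I}(1-\beta_i)\Big)\le2\mu\varepsilon=2\sqrt v\,(\sqrt w+\sqrt v)<\sqrt v/10 .$$

Since $\bar P^2>0=F^2$, we have $\bar K\neq0$, and so $N\ne0$. The Hodge index theorem then gives $P\cdot N\neq0$. This contradicts Lemma 6.2. Thus $w\ge1/625$, which is the first assertion.

If $a>0$, Lemma 6.2 gives $2\mu=P\cdot F\ge\sqrt v/10$. So $w\le400$, and (6.2) yields $a\le201$. ∎

Now put
$$H=201F-\bar K=\bar P/\mu+(201-a)F ,$$
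and let $C_1,\dots,C_s$ be the surviving components of $\Delta$.

**Lemma 6.4.** *The class $H$ is nef and integral, with $H^2>0$. The number $s$ and all intersection numbers among $H,\bar K,\bar C_1,\dots,\bar C_s$ are bounded. Moreover,*
$$0\le\bar P\cdot H\le\mu H^2,\qquad 0\le\bar P^2\le\mu^2H^2 .\tag{6.3}$$

*Proof.* The first sentence and (6.3) follow from the second expression for $H$.

Let $\varrho$ be the rank of $\langle E_1,\dots,E_n\rangle^\perp$. By (F1), $\bar K^2=10-4b_1(Z)-\varrho$. Also $\bar K^2>-4a\ge-804$, because $\bar P^2>0$. Hence $\varrho$, $\bar K^2$, $H^2$ and $K\cdot H$ are bounded.

By (6.3) and Lemma 6.3, $P\cdot H/\sqrt v$ is bounded. Lemma 6.1 then bounds $B\cdot H$, and hence $\sum_jH\cdot\bar C_j$. In particular, only boundedly many $C_j$ have $H\cdot\bar C_j>0$.

The remaining $\bar C_j$ lie in the negative definite space $H^\perp$, and they are linearly independent. Indeed, a relation would equate nonnegative combinations of two disjoint subsets of them. The common class would have nonnegative square, and so would vanish. This is impossible because $\Omega\cdot\bar C_j>0$. There are thus at most $\varrho$ of these curves, and $s$ is bounded.

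Finally, $\|x\|^2=2(H\cdot x)^2/H^2-x^2$ defines a Euclidean norm with $|x\cdot y|\le\|x\|\|y\|$. The norms of $H$ and $\bar K$ are bounded. The adjunction inequality gives
$$\|\bar C_j\|^2\le2(H\cdot\bar C_j)^2+2+\|\bar K\|\,\|\bar C_j\| ,$$
so $\|\bar C_j\|$ is bounded too. ∎

*Completion of the proof.* If Theorem A were false, there would be a sequence of actions as above with $v\to0$. By Lemma 6.3, $\mu\to0$, so $u_i\to0$ uniformly. Pass to a subsequence along which $s$ and the integers of Lemma 6.4 are constant, and $\ell(C_j)\to\lambda_j$.

In each term, put $Q=\bar K+\sum(1-\lambda_j)\bar C_j$. The numbers $Q\cdot H$ and $Q^2$ do not depend on the term. Since $\bar P=\bar K+\sum(1-\ell(C_j))\bar C_j$, (6.3) gives
$$Q\cdot H=\lim\bar P\cdot H=0,\qquad Q^2=\lim\bar P^2=0 .$$
By the Hodge index theorem, $Q=0$ in every term. Proposition 5.1 now contradicts $K_X\cdot\omega>0$. ∎

## 7. Proof of Theorem B

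The case $\kappa=2$ follows from (1.1). Let $\kappa\le1$, and assume $p>\max(23,\,1+b_1+b_2)$. A nontrivial rational representation of $G=\mathbb Z_p$ has dimension at least $p-1$, so $G$ acts trivially on rational cohomology.

Pass equivariantly to a minimal model. This preserves rationality of $[\omega]$ and does not increase $C_\omega$ [Ch1, Lemma 2.2]. The resulting action has a fixed point. If a sphere was blown down, it was invariant, and its image is fixed. Otherwise $2\chi+3\sigma=0$, so $\chi\neq0$ by hypothesis, and the Lefschetz theorem applies.

We use the notation of §2.2. Now $P^2=0$, and $Z$ has the same $b_1$ and $b^+$ as $X$.

We have $\Delta\ne0$. Otherwise all fixed points would be isolated, so $b^-(Z)>b^-(X)$. Then (F1) would give $P^2=K^2<K_X^2=0$.

**Lemma 7.1.** *Suppose that a contraction has all $u_i=0$, and that $P\cdot C=\bar K\cdot C=0$ for every component $C$ of $\Delta$. Then each connected component of the divisor $W=\Delta+\sum E_i$ has the form $W_j=c_j\bar F_j$, where:*

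1. *the matrix $(\bar C\cdot\bar C')$ of the surviving components of $W_j$ is $(0)$ or minus an affine ADE Cartan matrix, and $F_j$ is its primitive positive null vector;*
2. *$c_j\ge1/12$;*
3. *$\phi(\bar F_j)=pT_j$ for a nonzero effective integral divisor $T_j$ on $X$.*

*Proof.* The class of $W$ is $P-\bar K$, so $W$ is orthogonal to all its components. By Zariski's lemma, the intersection matrix of the components of $W_j$ is negative semidefinite, with kernel spanned by $W_j$. In particular, $W_j$ contains a surviving curve, and it contains a curve that is not a resolution curve.

Since $W_j\cdot e_i=0$ for all $i$, the divisor $W_j$ is the projection of its surviving part. So the matrix in assertion 1 is negative semidefinite, and its kernel is spanned by a positive vector. Its diagonal entries are $0$ or $-2$, because $K\cdot\bar C=0$. This proves assertion 1. The coefficients of $F_j$ are at most $6$, and one of them equals $1$.

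Thus $c_j$ is a coefficient of $\Delta$, so $c_j=a_j/p$ with $0<a_j<p$. By (2.1), the divisor $\phi(W_j)=(a_j/p)\,\phi(\bar F_j)$ is integral. This proves assertion 3.

If $W_j$ contains no $e_i$, then (2.1) shows that some component has coefficient at least $\frac12$. Hence $c_j\ge1/12$.

Otherwise, take the largest $i$ with $e_i\subset W_j$. The coefficient of $e_i$ in $W_j$ equals $c_jm_i(F_j)$ and is at least $1$. So it suffices to show that $m_i(F_j)\le12$. If the matrix is $(0)$, then (3.1) gives $m_i(F_j)\le2$. In the affine case, (3.1) shows that every component of $F_j$ has $m_i\le1$, and that those with $m_i=1$ are pairwise adjacent in the diagram. So there are at most two of them, unless the diagram is $\tilde A_2$, where all coefficients are $1$. This proves assertion 2. ∎

**Case 1: $b^+>1$.** Take a contraction with $\bar K$ nef and effective. All terms on the right of
$$0=P^2=P\cdot\bar K+\sum u_i+P\cdot\Delta,\qquad P\cdot\bar K=\bar K^2+\bar K\cdot\Delta$$
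are nonnegative, so they all vanish. Lemma 7.1 therefore applies. Since $K_X=\phi(\bar K)+\phi(W)$ and $W\neq0$,
$$K_X\cdot\omega\ge\tfrac{p}{12}\,T_1\cdot\omega>0 .$$
Hence $\kappa=1$ and $p\le12\,C_\omega$.

In the remaining cases $b^+=1$. By (F1), the pair $(b_1(X),b_2(X))$ is $(0,10)$ or $(2,2)$. We will use the following consequence of (2.1).

$(*)$ *No integral class $F$ orthogonal to all resolution curves satisfies $\Delta\cdot F=2$.*

Indeed, $2$ is not an integer multiple of $1-1/p$ when $p>3$.

**Case 2: $b^+=1$ and $\kappa=1$.** Write $P=xN$, with $x>0$ and $N$ primitive and integral. We have $K\cdot N=-\Delta\cdot N\le0$. Lemma 3.2 and $(*)$ force $K\cdot N=\Delta\cdot N=0$.

We claim that some contraction has all $u_i=0$ and $\bar K=-kN$ for an integer $k\le2$.

Suppose $b_1=0$. Take a contraction that is maximal subject to all $u_i=0$. Every curve with $N\cdot C=0$ then has $\bar K\cdot C\ge0$. Otherwise $\bar C$ would not be a multiple of $N$, so $\bar C^2<0$, and the contraction could be extended. By (F3), $K+N$ is effective. Its components are orthogonal to the nef class $N$. Therefore
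$$\bar K^2=\bar K\cdot(K+N)\ge0 .$$
Since $\bar K\cdot N=0$, the Hodge index theorem gives $\bar K=-kN$. As $\bar K+N$ is effective, $k\le1$.

Suppose $b_1=2$. Since $P\cdot\Delta=0$, every fixed surface is orthogonal to $K_X$. As $b_2(X)=2$, its class is proportional to $K_X$, so it is a torus. The fixed set has Euler characteristic $\chi(X)=0$, so there are no isolated fixed points. Hence $b_2(Z)=2$ and $K=-kN$, and we take the empty contraction. If $k>0$, then $Z$ is ruled by (F4), and pairing with a fibre gives $k\le2$. This proves the claim.

Lemma 7.1 now applies. Each $\bar F_j$ is effective, has square zero and is orthogonal to $N$. So $\bar F_j=f_jN$ for a positive integer $f_j$. Consequently
$$x=\sum c_jf_j-k,\qquad K_X=\frac{xp}{f_1}\,T_1 .$$
With $f=\sum f_j$, this gives $d\ge xp/f$.

If $f\ge48$, then $x\ge f/12-2\ge f/24$, and so $p\le24d$.

If $f<48$, it suffices to bound $x$ below by a universal positive constant. Since $\bar K^2=0$, the space $\langle E_1,\dots,E_n\rangle^\perp$ has rank at most $10$. So only finitely many collections of diagrams occur in Lemma 7.1.

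Suppose that $x\to0$ along a sequence of such actions. Pass to a subsequence along which $k$, the diagrams and the $f_j$ are constant, and $c_j\to c_j^\infty$. Then in every term
$$\bar K+\sum c_j^\infty\bar F_j=\Big(\sum c_j^\infty f_j-k\Big)N=0 .$$
Proposition 5.1 contradicts $K_X\cdot\omega>0$. Thus $p/d$ is bounded.

**Case 3: $b^+=1$ and $\kappa=0$.** Here $K=-\Delta\neq0$. If $b_1=2$, then $Z$ is ruled over a torus by (F4). Its fibre class is orthogonal to all spheres, which contradicts $(*)$.

If $b_1=0$, then $\sigma(X)=-8$, so $X$ is not spin by Rokhlin's theorem. Its integral canonical class is therefore a nonzero torsion class. Hence $H_1(X;\mathbb Z)$ has finite order $m\ge2$.

The universal abelian cover $\tilde X$ has torsion canonical class and satisfies $1-b_1+b^+=2m$. A symplectic 4-manifold with torsion canonical class has $b^+\le3$ [Ba, Li]. So $m=2$, and $\tilde X$ has $b_1=0$, $b^+=3$ and $b_2=22$.

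Since $p$ is odd, the action lifts to $\tilde X$. Since $p>23$, the lift is trivial on rational cohomology and has a fixed point. Case 1 excludes this, because $\kappa(\tilde X)=0$. ∎
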